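\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[french,english]{babel}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fct}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\mc}{\mathcal}
\newcommand{\fg}{\mathfrak g}
\newcommand{\td}{\operatorname{tr.deg.}}
\newcommand{\sep}{\operatorname{sep}}

\begin{document}

\title[Schanuel's conjecture for generic uniformizers]{Schanuel's conjecture for the uniformizer of a generic compact Riemann surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of Schanuel's conjecture, as a statement about complex numbers, for the uniformizing functions of almost every compact Riemann surface of genus at least three. For the same surfaces we prove the Lindemann-Weierstrass theorem with derivatives. The main step is an Ax-Schanuel theorem for Schwarzian differential equations whose accessory parameters are allowed to vary.

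\medskip
\noindent\textsc{R\'esum\'e.} Nous \'etablissons l'analogue num\'erique de la conjecture de Schanuel, ainsi que le th\'eor\`eme de Lindemann-Weierstrass avec d\'eriv\'ees, pour les uniformisantes de presque toute surface de Riemann compacte de genre au moins trois. La preuve repose sur un th\'eor\`eme d'Ax-Schanuel o\`u les param\`etres accessoires varient.
\end{abstract}

\maketitle

\section{Introduction}

Let $\phi$ be a transcendental analytic function. The algebraic relations between the arguments and the values of $\phi$ can be studied at two levels. When the arguments are themselves functions, the problem belongs to functional transcendence, and for $\phi=\exp$ it was solved by Ax \cite{Ax}. When the arguments are complex numbers, the expected answer for $\exp$ is Schanuel's conjecture, of which the Lindemann-Weierstrass theorem is one of the few known cases. The functional theorems take their names and their shape from the numerical statements. This paper is about the numerical statements, for the functions which uniformize algebraic curves.

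Let $\Gamma\subset{\rm PSL}_2(\mathbb R)$ be a Fuchsian group of the first kind and let $j_\Gamma$ be a nonconstant automorphic function for $\Gamma$. It solves a \emph{Schwarzian equation}
\begin{equation}\tag{$\star$}
S_t(y)+(y')^2R=0,
\end{equation}
where $R$ is a rational function on $X=\Gamma\backslash\mathbb H$. The functional theory of these equations is well developed. Pila and Tsimerman \cite{PT} proved the Ax-Schanuel theorem for the modular function. Casale, Freitag and Nagloo \cite{CFN} proved the Ax-Lindemann-Weierstrass theorem in genus zero. With Bl\'azquez-Sanz they studied equations with generic parameters in \cite{BCFN1}, and then proved the Ax-Schanuel theorem for every $\Gamma$ in \cite{BCFN2}. Much less is known about numbers. For the modular function, the analogue of Schanuel's conjecture for one point is Schneider's theorem \cite{Sch}, and it is open for two points. As far as we know, it has not been established for any Fuchsian group.

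We prove it for almost every compact $X$ of genus $g\geq3$. Normalize $\Gamma$ so that $0,1,\infty$ are fixed points of hyperbolic elements. Let $K\subset\CC$ be the algebraically closed field generated by the moduli of $X$, the accessory parameters of $(\star)$ and the matrix entries of $\Gamma$, and take $j_\Gamma$ defined over $K$. We show in Theorem \ref{main} that, outside a set of measure zero in the moduli space, \emph{all} points $t_1,\ldots,t_n\in\mathbb H$ in distinct $\Gamma$-orbits satisfy
\[\td_KK\big(t_1,j_\Gamma(t_1),\ldots,t_n,j_\Gamma(t_n)\big)\geq n.\]
If moreover the $t_i$ are algebraic numbers, or merely lie in $K$, then the $3n$ numbers $j_\Gamma(t_i),j'_\Gamma(t_i),j''_\Gamma(t_i)$ are algebraically independent over $K$.

The idea that a functional theorem gives a numerical one at a generic parameter is due to Bays, Kirby and Wilkie \cite{BKW}, who treated the functions $x^\lambda$. Eterovi\'c \cite{Ete} applied it to the modular function twisted by generic matrices. In those cases the parameter can be absorbed into the arguments of one fixed differential equation. Here it cannot, because the monodromy of $(\star)$ changes with the accessory parameters. We therefore need an Ax-Schanuel theorem along a family of equations, and this is Theorem \ref{family}.

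In Section \ref{fixedeq} we recall what we need from \cite{BCFN2}. In Section \ref{fixedpts} we treat points which stay fixed as the parameters vary. The argument uses growth rates at infinity, as in the proof by Dumas and Kent \cite{DK} that Bers slices are Zariski dense. Section \ref{moving} treats moving points and is the heart of the paper. The difficulty is that a point defined by implicit equations usually has a natural boundary as a function of the parameters. We show that this cannot happen when there are more equations than unknowns. The numerical results are deduced in Section \ref{numbers}.

The method has two limits. It does not name a particular group, and so it says nothing about arithmetic or triangle groups. Also, we obtain the inequality with derivatives only when each point has $t_i$ or $j_\Gamma(t_i)$ in $K$.

\section{Summary of the case of a fixed equation}\label{fixedeq}

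\subsection{The family of Schwarzian equations}
Let $X=\Gamma\backslash\DD$ be a compact Riemann surface of genus $g\geq 3$, with covering map $\pi:\DD\to X$. We call $X$ \emph{maximal} if $\Gamma$ equals its commensurator. Maximal surfaces are dense in Teichm\"uller space. Indeed, a generic $\Gamma$ lies in no larger Fuchsian group \cite{Green}, and it is not arithmetic, so its commensurator is discrete \cite{Marg}.

Put $G={\rm PSL}_2(\CC)$, with Lie algebra $\fg$, and let $Q\cong\CC^{3g-3}$ be the space of holomorphic quadratic differentials on $X$. For $q\in Q$ let $f_q:\DD\to\PP^1$ be the solution of $S_z(f)=q$ with $f_q(z)=z+O(z^3)$. It is a quotient of two solutions of
\begin{equation}\label{linear}
\psi''+\tfrac12q\psi=0,
\end{equation}
and these are entire in $q$. The local maps $\pi\circ f_q^{-1}$ solve the Schwarzian equation on $X$ with accessory parameters $q$. We have $f_q\circ\gamma=\rho_q(\gamma)\circ f_q$ for a representation $\rho_q:\Gamma\to G$ with Zariski dense image.

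We call $q$ \emph{small} if it lies in a fixed neighborhood of $0$ on which $f_q$ extends to an injection $\overline\DD\to\CC$, continuous in $(q,z)$. For small $q$ the representation $\rho_q$ is quasi-Fuchsian. It is then faithful, and it sends noncyclic subgroups to Zariski dense subgroups. See \cite{Dumas} for these facts.

Let $P$ be the four-dimensional variety of $2$-jets of local biholomorphisms from $X$ to $\PP^1$. A jet has a source $x\in X$, a target $t\in\PP^1$ and a linear part $u$. The group $G$ acts on the target, and makes $P$ a principal bundle over $X$. Let $\sigma_q(z)\in P$ be the jet of $f_q\circ\pi^{-1}$ determined by $z\in\DD$. Then
\[\sigma_q(\gamma z)=\rho_q(\gamma)\sigma_q(z).\]
The curves $h\sigma_q(\DD)$, $h\in G$, are the leaves of an algebraic connection $\nabla_q$. Its connection form at $h\sigma_q(z)$ is $\Omega=dh\,h^{-1}$. Evaluating this vector field on $\PP^1$ at $t$ gives the \emph{contact form} $\theta=dt-u\,dx$.

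We use the same letters on $P^n$, and write $\fg_i$ for the $i$-th factor of $\fg^n$. If $p$ is a smooth point of a subvariety $W\subset P^n$, we put
\[T_W(p)=\Omega(T_pW)\subset\fg^n.\]
We write $x_i=\pi(z_i)$. Two maps are \emph{distinct} if they are not identically equal.

\subsection{The Ax-Schanuel theorem}
In this subsection $X$ is maximal.

\begin{fct}{\cite[Theorem A]{BCFN2}}\label{BCFN}
Consider a flat algebraic principal connection over a smooth irreducible variety $Y$, with semisimple structure group $H$ and Zariski dense monodromy. Let $\mc U$ be an irreducible analytic germ in a leaf, whose projection is Zariski dense in $Y$. Then the Zariski closure of $\mc U$ has dimension at least $\dim H+\dim\mc U$.
\end{fct}

\begin{lem}\label{pair}
Let $x,x':Y\to X$ be holomorphic maps from a compact Riemann surface, with $x$ nonconstant. Suppose that the Zariski closure of the monodromy of $(x^*\nabla_q,x'^*\nabla_{q'})$ does not contain $G\times1$. Then $x=x'$ and $q=q'$.
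\end{lem}
\begin{proof}
Since $x_*\pi_1(Y)$ has finite index in $\Gamma$, the map $x'$ is also nonconstant, and by Goursat's lemma the two monodromies are conjugate. So $f_q$ and $f_{q'}$ define two sections $s,s'$ of one flat $\PP^1$-bundle over $Y$. Their normal bundles $x^*TX$ and $x'^*TX$ have negative degree. Distinct sections satisfy $s^2+s'^2=2s\cdot s'\geq0$, so $s=s'$.

It follows that $x$ and $x'$ have the same ramification. The two pullbacks of the hyperbolic metric then have the same cone angles, so they are equal by the maximum principle. Hence the lifts of $x$ and $x'$ differ by an automorphism of $\DD$. This automorphism commensurates $\Gamma$, so it lies in $\Gamma$. Thus $x=x'$, and then $q=q'$.
\end{proof}

\begin{prop}\label{AS}
Let $q_1,\ldots,q_m\in Q$, and let $\mc U\subset\DD^m$ be an irreducible analytic germ on which the $x_i$ are nonconstant and the pairs $(x_i,q_i)$ are distinct. Let $Z\subset P^m$ be the Zariski closure of the image of $\mc U$ under $(\sigma_{q_1},\ldots,\sigma_{q_m})$. Then $\dim Z\geq3m+\dim\mc U$, and $T_Z=\fg^m$ generically.
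\end{prop}
\begin{proof}
Apply Lemma \ref{pair} to a general curve in the Zariski closure of $\pi(\mc U)$. The monodromy is Zariski dense in every pair of factors, hence in $G^m$, and Fact \ref{BCFN} gives the inequality. For the last assertion, enlarge $\mc U$ to a component of the preimage of $Z$. At a generic point, the constant rank theorem gives $\dim T_Z=\dim Z-\dim\mc U$.
\end{proof}

\begin{cor}\label{manyq}
Let $\mc U\subset\DD^n$ be an irreducible germ of a curve on which the $x_i$ are nonconstant and distinct. For all but at most $n-1$ values of $q$, the functions $f_q(z_1),\ldots,f_q(z_n)$ on $\mc U$ are algebraically independent over $\CC(x_1,\ldots,x_n)$.
\end{cor}
\begin{proof}
If there are $m$ exceptional values, apply Proposition \ref{AS} to the $nm$ pairs. It gives $3nm+1\leq n+m(3n-1)$.
\end{proof}

\begin{lem}\label{vertical}
Fix $q$. Let $W\subset P^n$ be a smooth locally closed subvariety at each point of which the $x_i$ are distinct and $T_W$ contains no $\fg_i$. Let $H\subset G^n$ be a connected algebraic subgroup. Let $N\subset W$ be a connected complex submanifold whose points are written $h\sigma_q(z)$, where $z:N\to\DD^n$ is holomorphic and $h:N\to H$ is a holomorphic submersion. Then $z$ is constant.
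\end{lem}
\begin{proof}
Suppose that $z_i$ is not constant. Let $Z$ and $Z_0$ be the Zariski closures of $N$ and $\sigma_q(z(N))$. Then $HZ$ and $HZ_0$ have the same closure $Z_1$. Proposition \ref{AS}, applied to the nonconstant coordinates, shows that $T_{Z_0}\supset\fg_i$ generically. As $\fg_i$ is an ideal, $T_{Z_1}\supset\fg_i$ on a dense $H$-invariant open set. By generic smoothness, at a generic $p\in N$ we have $T_{Z_1}(p)=T_Z(p)+\operatorname{Lie}H$. Both summands lie in $T_W(p)$, the second because $h$ is a submersion. This is a contradiction.
\end{proof}

\subsection{Tools from analysis}
We will use the following standard results.

\begin{fct}\label{tame}
\begin{enumerate}
\item In a globally subanalytic family of bounded sets of dimension at most $d$, contained in a fixed compact set, the $d$-dimensional volume is uniformly bounded. For $d=0$ this bounds the number of points \cite{YC}.
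\item A limit of complex analytic sets of pure dimension $d$ and locally bounded volume is empty or is analytic of pure dimension $d$ \cite{Bishop}.
\item Let $\xi,\eta\geq0$ be continuous globally subanalytic functions on a closed subset of $\mathbb R^m$, and suppose that $\xi$ vanishes wherever $\eta$ does. Then $\xi(v)^e\leq(2+|v|)^e\eta(v)$ for some $e$ \cite{vdDM}.
\item If a holomorphic function on a disc has no zero and is at most $p$-to-one, then on the disc of half the radius its modulus varies by a factor bounded in terms of $p$ \cite{Hayman}.
\end{enumerate}
\end{fct}

\begin{fct}{\cite[Chapter V]{RY}}\label{BM}
The image of Brownian motion on a Riemann surface under a nonconstant holomorphic function is a time change of planar Brownian motion. So almost surely it either converges, or comes arbitrarily close to every point at arbitrarily late times. A nonconstant meromorphic function converges to a prescribed value with probability zero.
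\end{fct}

\section{Points which do not move}\label{fixedpts}

The aim of this section is the following result.

\begin{prop}\label{constant}
Let $z_0=0,z_1,\ldots,z_m\in\DD$ have distinct images in $X$, where $m\geq0$. Then, as functions of $q\in Q$,
\[\td_{\CC(q)}\CC\big(q,\rho_q,\sigma_q(z_1),\ldots,\sigma_q(z_m)\big)=6g-3+3m.\]
\end{prop}

The upper bound holds because the irreducible representations of $\Gamma$ in $G$ form a variety of dimension $6g-3$. For the lower bound we restrict to a ray $q=-2s^2\phi$ and let $s\to+\infty$. The Riccati equation $v'+v^2=s^2\phi$ attached to \eqref{linear} has two formal solutions
\[v^\pm=\sum_{k\geq0}u_k\,(\pm s)^{1-k},\qquad u_0=\sqrt\phi.\]
The recursion for the $u_k$ shows that
\begin{equation}\label{uk}
u_k=\phi^{(1-3k)/2}\big(c_k(\phi')^k+\phi\cdot(\text{a differential polynomial in }\phi)\big),
\end{equation}
with universal constants $c_k$. The bicanonical bundle is very ample, since $g\geq3$. So a generic $\phi$ with $\phi(z_i)=0$ has simple zeros and does not vanish at the other $z_l$.

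\begin{lem}\label{formal}
For almost every $\phi$, the $2m+2$ series $v^\pm(z_i)$ are algebraically independent over $\CC(s)$.
\end{lem}
\begin{proof}
Independence is expressed by the nonvanishing of countably many minors. So it is enough to prove it over $\CC(Q)(s)$, with $\phi$ variable. We show that the two series at $z_i$ are independent over the field generated by $\phi$, $s$ and the series at the other points.

Take $a=\phi(z_i)$ as one of the linear coordinates on $Q$. Let $\mathbb F$ be the algebraic closure of the function field of $\{a=0\}$, and let $b\in\mathbb F^*$ be the value of $\phi'(z_i)$. Expand everything in powers of $a^{1/2}$ and $s^{-1}$, and give $a$ weight $2$ and $s$ weight $-3$. By \eqref{uk}, the part of lowest weight of $v^\pm(z_i)$ is
\[\pm sa^{1/2}A(\pm\xi),\qquad\text{where }A(\xi)=\sum c_k\xi^k\text{ and }\xi=bs^{-1}a^{-3/2}.\]
Any nonzero polynomial in $\phi$, $s$ and the other series lies in $\mathbb F[[a]]((s^{-1}))$, so its part of lowest weight is a Laurent polynomial in $a$ and $s$. Therefore a relation would give a relation between $A(\xi)$ and $A(-\xi)$ over $\mathbb F(\xi)$, and hence over $\CC(\xi)$. But $\pm z^{1/2}A(\pm z^{-3/2})$ are the logarithmic derivatives of two independent formal solutions of the Airy equation $\psi''=z\psi$. They are algebraically independent over $\CC(z)$, because the Galois group of that equation is ${\rm SL}_2(\CC)$ \cite{Magid}.
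\end{proof}

Suppose that $\phi$ has simple zeros, none of them at the $z_i$. Let $\hat X\to X$ be the double cover on which $\sqrt\phi$ is a $1$-form. It has genus $4g-3$. Let $Z\subset\hat X$ be the preimage of $\{x_0,\ldots,x_m\}$. A piecewise smooth path in $\hat X$ is \emph{positive} if $\operatorname{Re}\sqrt\phi>0$ along it.

\begin{lem}\label{periods}
For almost every $\phi$, each point of $Z$ lies on a positive loop, and the numbers $\operatorname{Re}\int_c\sqrt\phi$, for $c$ a positive path with ends in $Z$, span a $\QQ$-vector space of dimension $6g-5+m$.
\end{lem}
\begin{proof}
The straight line flow of $\sqrt\phi$ is minimal in all but countably many directions. So any two points where $\sqrt\phi\neq0$ are joined by a positive path. Represent a class in $H_1(\hat X,Z)$ by polygonal paths whose sides are positive or reverses of positive paths, and join each vertex to a point of $Z$ by positive paths in both directions. This shows that positive paths generate $H_1(\hat X,Z)$.

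The part of $H_1(\hat X,Z;\QQ)$ which is odd for the covering involution has dimension $(6g-6)+(m+1)$. It remains to show that an odd class $c$ is zero if $\operatorname{Re}\int_c\sqrt\phi$ vanishes for an open set of $\phi$. In that case $\int_c\sqrt\phi$ is constant, so it is zero by homogeneity. Continue it to a generic point of $\{\phi(z_i)=0\}$. If the boundary of $c$ involved the points above $x_i$, the integral would contain a nonzero term in $\phi(z_i)^{3/2}$. So $c$ is an absolute class. Differentiating in $\phi$ gives $\int_c\dot\phi/\sqrt\phi=0$ for all $\dot\phi\in Q$. These are all the odd holomorphic forms on $\hat X$, and $c$ is real. Hence $c=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{constant}]
Choose $\phi$ as in the two lemmas. We use the classical WKB estimate \cite[Chapter 3]{Fed}. Along a positive path $c$, the transport matrix for $(\psi,\psi')$ is $\exp(s\int_c\sqrt\phi)$ times a matrix with an asymptotic expansion in powers of $s$. This expansion has rank one. Its kernel is spanned by $(1,v^-)$ at the start of $c$, and its image by $(1,v^+)$ at the end.

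The upper left entries give $6g-5+m$ functions $e_\nu(s)$ with $\log|e_\nu|=\ell_\nu s+O(\log s)$, where the $\ell_\nu$ are linearly independent over $\QQ$. The slopes of the eigenlines of positive loops give $2m+2$ functions $y_\mu(s)$ whose asymptotic expansions are the $v^\pm(z_i)$. All these functions are algebraic over the restriction of our field to the ray.

Consider a nonzero polynomial $\sum_\alpha R_\alpha(s,y)e^\alpha$. By Lemma \ref{formal}, each nonzero $R_\alpha(s,y)$ is asymptotic to a nonzero multiple of a power of $s$. The monomials $e^\alpha$ have different exponential rates, so one term dominates. The transcendence degree over $\CC(s)$ is therefore at least $6g-3+3m$ on almost every ray, and the proposition follows.
\end{proof}

\section{Points which move with the accessory parameters}\label{moving}

Throughout this section $X$ is maximal. We fix a line $q=q_0+\lambda q_1$ in $Q$ with $q_0$ small, and write $f_\lambda,\rho_\lambda,\sigma_\lambda$. Let $\mc M$ be the field of meromorphic functions of $\lambda\in\CC$. The $\rho_\lambda$ define a faithful representation $\rho:\Gamma\to G(\mc M)$. We will prove the following.

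\begin{thm}\label{line}
Let $z_1,\ldots,z_n$ be nonconstant germs of holomorphic functions of $\lambda$ with values in $\DD$, such that the $x_i$ are distinct. Put $p_i=\sigma_\lambda(z_i)$ and $t_i=f_\lambda(z_i)$.
\begin{enumerate}
\item We have $\td_{\mc M}\mc M(t_1,x_1,\ldots,t_n,x_n)\geq n$.
\item If for each $i$ one of $t_i,x_i$ is algebraic over $\mc M$, then $\td_{\mc M}\mc M(p_1,\ldots,p_n)=3n$.
\end{enumerate}
\end{thm}

Most of the work goes into continuing a minimal counterexample over the whole $\lambda$-plane. This is not automatic: the germ defined by $f_\lambda(z)=t_0$ has a natural boundary where the limit set of $\rho_\lambda$ crosses $t_0$. We first show that a counterexample has boundedly many local branches, and then that it cannot move exponentially fast. Potential theory turns these two facts into a bound on its speed.

\subsection{Circuits}
Let $V\subset P^n$ be the Zariski closure of $(p_1,\ldots,p_n)$ over $\mc M$. It has a fiber $V_\lambda$ for every $\lambda$ outside a discrete set, and $T_V$ is computed in these fibers.

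\begin{defn}
A tuple $(z_1,\ldots,z_n)$ as in Theorem \ref{line}, with $n\geq1$, is a \emph{circuit} if at the generic point of $V$ the space $T_V$ contains no $\fg_i$.
\end{defn}

We fix a circuit until Subsection \ref{end}. Lemma \ref{vertical} with $H=1$, applied to translates of the fibers, shows that $\Omega$ is injective on the generic tangent space of $V$. Put
\[\Lambda=\{\gamma\in\Gamma^n:\rho(\gamma)V=V\}.\]

\begin{lem}\label{classes}
The indices $i$ for which the $i$-th projection of $\Lambda$ is not cyclic are partitioned into \emph{classes}, each with at least two elements. For $i,l$ in one class $A$ there is $h_{il}\in G(\mc M)$ with $\rho(\gamma_l)=h_{il}\rho(\gamma_i)h_{il}^{-1}$ for all $\gamma\in\Lambda$. Moreover $V$ is invariant under the subgroup $\{(h_{il}hh_{il}^{-1})_{l\in A}:h\in G\}$ of $G^A$.
\end{lem}
\begin{proof}
The Lie algebra of the Zariski closure of $\rho(\Lambda)$ lies in $T_V$, so it contains no $\fg_i$. It surjects onto $\fg_i$ exactly when the $i$-th projection of $\Lambda$ is not cyclic. In that case one simple ideal of a Levi factor maps onto $\fg_i$, while the radical and the other simple ideals map to zero. The classes are the supports of these simple ideals. The projection to $\fg_i\times\fg_l$ is the graph of an inner automorphism, and the corresponding subgroup of $G\times G$ is its own normalizer. This gives $h_{il}$, which is unique and hence defined over $\mc M$.
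\end{proof}

We call a class \emph{diagonal} if all its $h_{il}$ lie in $\rho(\Gamma)$. After replacing the $z_l$ by $\Gamma$-translates, we may assume that $h_{il}=1$ on each diagonal class. Let $H_1\subset G^n$ be the product of the diagonal copies of $G$ for these classes, and let $\Lambda_1\subset\Lambda$ be the product of the diagonal copies of $\Gamma$.

By a \emph{polynomial} we mean an algebraic section over $P^n$, with coefficients entire in $\lambda$, of a power of the pullback of the canonical bundle of $X^n$. We measure it with the hyperbolic metric. For $(\lambda,z)$ in a compact set and $M\in G^n$, its value at $M\sigma_\lambda(z)$ is bounded by a power of $2\|M\|$.

The quotient $P^n/H_1$ is affine over $X^n$, and $V$ is $H_1$-invariant. So there are $H_1$-invariant polynomials $F_1,\ldots,F_m$ which define $V$, and an $H_1$-invariant polynomial $B$, not zero on $V$, such that the following hold on $V^\circ=V\cap\{B\neq0\}$.
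\begin{itemize}
\item The fibers of $V^\circ$ satisfy the hypotheses of Lemma \ref{vertical}, and $\Omega$ is injective on their tangent spaces.
\item The Jacobian of $F_1,\ldots,F_n$ along the leaves is invertible. By the Nullstellensatz, its inverse at $M\sigma_\lambda(z)$ is polynomially bounded in $\|M\|$ and $1/\|B\|$.
\end{itemize}

The germ $(\lambda,z(\lambda))$ thus lies on a one-dimensional component $C_0$ of the analytic set $\{\sigma_\lambda(z)\in V\}\subset\CC\times\DD^n$. Its $\Lambda$-translates are also components, so $C=\Lambda C_0$ is a closed analytic curve. Let $\Sigma$ be the normalization of $C_0$, and let $\overline\Sigma$ be the normalization of $\Lambda\backslash C$. Then $\Sigma$ covers $\overline\Sigma$, and $\overline\Sigma$ maps properly to $\CC\times\Lambda\backslash\DD^n$. Every local branch of $C$ is Zariski dense in $V$. So two branches with the same germ $x(\lambda)$ differ by an element of $\Lambda$. In other words, \emph{a branch of $\overline\Sigma$ is determined by its germ $x(\lambda)$}.

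Let $d$ be the maximum of the hyperbolic distances on $\DD^n$. For a diagonal class $A$ put $\sep_A(z)=\max_{i,l\in A}d(z_i,z_l)$.

\begin{defn}
An index $i$ is \emph{active} at $z$ unless it belongs to a diagonal class $A$ with $\sep_A(z)<1$. A path in $\Sigma$ is \emph{essential} if some $i$ is active all along it and the image of the path under $z_i$ has diameter at least $1$.
\end{defn}

Activity is $\Lambda$-invariant, and the set $\{\sep_A\leq3\}$ is compact in $\Gamma\backslash\DD^A$. So there is a constant $\Delta$ such that every path of diameter at least $\Delta$ in $\Lambda_1\backslash\DD^n$ contains an essential path. The same then holds for $\Lambda\backslash\DD^n$. In particular, any essential path can be shortened to an essential path of diameter at most $\Delta$ modulo $\Lambda_1$.

\subsection{Two auxiliary functions}
The \emph{height} of a point $(\lambda,z)$ of $C$ is
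\[\mathsf h=d(0,z)+\log^+\frac1{\|B(\lambda,\sigma_\lambda(z))\|}.\]
Let $\omega_i$ be the hyperbolic area form in the variable $z_i$. The letter $c$ will denote constants which may change from line to line.

\begin{lem}\label{weight}
On the part of $\Sigma$ above any disc in the $\lambda$-plane, there is a continuous function $w$ with values in $[0,\infty]$, finite outside a discrete set, such that $w\geq\mathsf h$ and $dd^cw\leq c\sum_{i\text{ active}}\omega_i$.
\end{lem}
\begin{proof}
Put $D_i=-\log(1-|z_i|^2)$. For a diagonal class $A$, choose a smooth $\Gamma$-invariant function $\chi:\DD^A\to[0,1]$, equal to $1$ where $\sep_A\leq1$ and to $0$ where $\sep_A\geq2$. Put
\[D_A=-\frac\chi2\log\sum_{i,l\in A}|z_i-z_l|^2+\frac{1-\chi}{|A|}\sum_{i\in A}D_i.\]
Where $1\leq\sep_A\leq2$, the two functions being glued differ by a bounded function with bounded hyperbolic derivatives. So $dd^cD_A\leq c\sum_{i\in A}\omega_i$ everywhere, and $dd^cD_A\leq0$ where $\sep_A<1$. Also $D_A\geq|A|^{-1}\sum_AD_i-c$.

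Let $D$ be the sum of the $D_A$ and of the $D_i$ for the remaining indices. In the trivialization by $dz$, the section $B\circ\sigma$ is a holomorphic function bounded by $ce^{c\,d(0,z)}$. We may take $w=c+cD-\log|B\circ\sigma|$ with $c$ large.
\end{proof}

We fix a nonprincipal ultrafilter on $\mathbb N$. Limits are taken along it, and ``for most $k$'' refers to it. Given a sequence $\gamma_k\in\Gamma^n$, we put
\[\Lambda_\infty=\{\gamma\in\Gamma^n:\gamma_k\gamma\gamma_k^{-1}\in\Lambda\text{ for most }k\}.\]

\begin{rem}\label{twist}
Suppose that the $i$-th projection of $\Lambda_\infty$ is not cyclic. Then $i$ lies in a class $A$. For $l\in A$, the element $\rho(\gamma_{k,l})^{-1}h_{il}\rho(\gamma_{k,i})$ is determined by how it conjugates two noncommuting elements. So it has the same value $h_l$ for most $k$, and $\rho(\gamma_l)=h_l\rho(\gamma_i)h_l^{-1}$ for all $\gamma\in\Lambda_\infty$. If $h_l=\rho(\beta_l)$ with $\beta_l\in\Gamma$ for every $l\in A$, then $A$ is diagonal and $\gamma_{k,l}\beta_l=\gamma_{k,i}$ for most $k$.
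\end{rem}

\begin{lem}\label{psh}
Let $\zeta\in\DD^n$ and let $i$ be an index. If $i$ lies in a diagonal class $A$, assume that $\sep_A(\gamma_k\zeta)$ does not tend to $0$. Then there are a set of indices $I\ni i$ and a bounded continuous $\Lambda_\infty$-invariant plurisubharmonic function on $\DD^I$ which is strictly plurisubharmonic near $\zeta_I$.
\end{lem}
\begin{proof}
If the $i$-th projection of $\Lambda_\infty$ is cyclic, the quotient of $\DD$ by it is a bounded plane domain, and we take $I=\{i\}$. Otherwise let $l\neq i$ be in the class of $i$, and put $I=\{i,l\}$. Choose a small parameter $\lambda$ at which $h_l$ has an invertible value $\left(\begin{smallmatrix}a&b\\a'&b'\end{smallmatrix}\right)$, and write $f=f_\lambda$. The holomorphic function
\[\Psi(z)=f(z_l)\big(a'f(z_i)+b'\big)-\big(af(z_i)+b\big)\]
is bounded, and for $\gamma\in\Lambda_\infty$ it satisfies
\[|\Psi(\gamma z)|^2=|\Psi(z)|^2\left|\frac{(f\circ\gamma_i)'(z_i)\,(f\circ\gamma_l)'(z_l)}{f'(z_i)\,f'(z_l)}\right|.\]
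The right side tends to $0$ locally uniformly as $(\gamma_i,\gamma_l)\to\infty$. Hence
\[\sup_{\gamma\in\Lambda_\infty}|\Psi(\gamma z)|^2\big(1+|\gamma_iz_i|^2+|\gamma_lz_l|^2\big)\]
is bounded, continuous, invariant and plurisubharmonic. Near a point where $\Psi\neq0$, it is a maximum of finitely many strictly plurisubharmonic functions.

Add the functions obtained from two values of $\lambda$. We are done if $\zeta_I$ is not a common zero of the two functions $\Psi$. If it is an isolated common zero, we add a small multiple of a cut-off of $|z_I-\zeta_I|^2$, together with its translates.

In the remaining case $\zeta_I$ lies on a curve of common zeros. By Corollary \ref{manyq}, this curve is $z_l=\beta_lz_i$ for some $\beta_l\in\Gamma$. The value of $h_l$ at $\lambda$ is then $\rho_\lambda(\beta_l)$. Since $\rho_\lambda$ is faithful, $\gamma_l=\beta_l\gamma_i\beta_l^{-1}$ on $\Lambda_\infty$, and so $h_l=\rho(\beta_l)$. If this happened for every $l$ in the class, Remark \ref{twist} would show that the class is diagonal and that $\sep_A(\gamma_k\zeta)=0$ for most $k$. This was excluded.
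\end{proof}

\subsection{Bounded valence}
The first use of overdeterminacy is that many nearby branches would lie on one translate of $V$, and together they would violate Proposition \ref{AS}.

\begin{prop}\label{valence}
Let $O_k\subset\overline\Sigma$ be connected open sets such that $\lambda(O_k)$ shrinks to a point $\lambda_*\in\CC$, and let $\gamma_k\in\Gamma^n$. There is $N_0$ such that, for every $R$ and most $k$, the function $\lambda$ is at most $N_0$-to-one on
\[O_k(R)=\{y\in O_k:d(z(y),\Lambda\gamma_k0)<R\}.\]
\end{prop}
\begin{proof}
Call $i$ \emph{tame} if, for most $k$, the image of $O_k$ under $(\lambda,x_i)$ lies in one fixed analytic curve which is finite over a disc around $\lambda_*$. By the identity theorem, it is enough that one branch of $O_k$ should lie in that curve. The tame coordinates have a bounded number of germs above any $\lambda$. So it is enough to bound the number of tuples of germs of the other coordinates.

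Put $N=7n$. Suppose that for some $R$ and most $k$, the number of these tuples above some $\lambda_k$ exceeds a large constant depending only on $n$. By the sunflower lemma we can select $N$ branches $x^1,\ldots,x^N$ and a nonempty set $E$ of indices which are not tame, such that:
\begin{itemize}
\item the $N|E|$ germs $x^a_i$ with $i\in E$ are all distinct;
\item if $i\notin E$ is not tame, then the germ $x^a_i$ does not depend on $a$.
\end{itemize}
We may assume that $E$ does not depend on $k$. Lift the branches to germs $z^a$ of $\gamma_k^{-1}C$ within distance $R$ of $0$. Together they form a germ of a curve in $\CC\times\DD^{nN}$, and the base points of these germs converge. At the limit point, let $\mc U$ be the smallest analytic germ which contains the $k$-th curve for most $k$. It is irreducible.

Let $Z\subset(P^n)^N$ be the constructible set over $\mc M$ of those tuples $(p^a)$ for which some $M\in G^n$ sends every $p^a$ into $V^\circ$. Our curves map to $Z$, with $M=\rho(\gamma_k)$. By minimality, a dense open subset of $\mc U$ maps to $Z$. On a fiber of the projection of $V^\circ_\lambda$ to the coordinates outside $E$, the form $\Omega$ embeds the tangent spaces into $T_V\cap\fg^E\neq\fg^E$. Hence, once all coordinates outside $E$ are fixed, $Z_\lambda$ has dimension at most $3n+N(3|E|-1)$.

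Now take a generic fiber $\mc U_\lambda$ of $\mc U$. The tame coordinates are constant on it. For any other $i\notin E$, the $z^a_i$ are $\Gamma$-translates of each other. So the coordinates outside $E$ contribute at most $4n$, and the Zariski closure of $\sigma_\lambda(\mc U_\lambda)$ has dimension at most
\[4n+3n+N(3|E|-1)=3N|E|.\]

For $i\in E$, the function $x^a_i$ is not constant on $\mc U_\lambda$. Otherwise $(\lambda,x^a_i)$ would have rank one on $\mc U$. Its image would then lie in the image of a generic curve of $\mc U$ through the base point, and $i$ would be tame. The $x^a_i$ with $i\in E$ are also distinct on $\mc U_\lambda$. By Proposition \ref{AS} the same Zariski closure has dimension at least $3N|E|+1$, a contradiction.
\end{proof}

\subsection{There is no exponentially fast motion}
The second use of overdeterminacy rests on the fact that, on an exponentially small disc, $\rho_\lambda(\gamma)$ is very close to a polynomial of bounded degree in $\lambda$.

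\begin{prop}\label{fast}
Fix $N\geq1$ and a bounded subset of $\CC$. There is $\epsilon>0$ such that no essential path satisfies $|\lambda-a|\leq\epsilon e^{-\mathsf h/N}$ at all its points, for any $a$ in that subset.
\end{prop}
\begin{proof}
Suppose that there are such paths for $a_k\to\lambda_*$ and $\epsilon_k\to0$. We may assume that they are essential for the same index $i$, and that they have diameter at most $\Delta$ modulo $\Lambda_1$. On the $k$-th path take a point where $d(0,z)$ is least, and choose $\gamma_k$ so that $\gamma_k0$ is at bounded distance from it. Move each point of the path by an element of $\Lambda_1$ to within $\Delta$ of this point, and then apply $\gamma_k^{-1}$. We obtain sets $E_k\subset\gamma_k^{-1}C$ inside a fixed compact set.

Put $M_k(\lambda)=\rho_\lambda(\gamma_k)$, lifted to ${\rm SL}_2(\CC)^n$. Put $s=|\lambda-a_k|$, and discard the finitely many points where $s=0$. At each point of $E_k$ we have $s\leq\epsilon_k$ and
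\[M_k\sigma_\lambda(z)\in V,\qquad\|B(\lambda,M_k\sigma_\lambda(z))\|\geq s^c,\qquad\sup_{|\lambda'-a_k|\leq1}\|M_k(\lambda')\|\leq s^{-c}.\]
Put $F^k_\nu(\lambda,p)=F_\nu(\lambda,M_k(\lambda)p)$. This is a fixed polynomial expression in the entries of $M_k$. Let $\tilde F^k_\nu$ be the result of replacing $M_k$ by its Taylor polynomial of degree $\delta$ at $a_k$. Cauchy's estimates give $\|\tilde F^k_\nu-F^k_\nu\|\leq s^{\delta-c}$ for bounded $p$. The Jacobian of $F^k_1,\ldots,F^k_n$ in the variables $z$ is at least $s^c$ in modulus. Here and below, $c$ does not depend on $k$, on $\delta$, or on the exponents $\kappa$ and $e$ introduced later. For fixed $\delta$, the $\tilde F^k_\nu$ restricted to a compact set belong to one globally subanalytic family, so Fact \ref{tame} applies to their zero sets.

\medskip\noindent\emph{Step 1: the limit curve.}
For large $\delta$, the implicit function theorem puts each point of $E_k$ within distance $s$ of the one-dimensional part of the common zero set of $\tilde F^k_1\circ\sigma,\ldots,\tilde F^k_n\circ\sigma$. By Fact \ref{tame}, the limit $E$ of the $E_k$ lies in an analytic curve. The set $x_i(E)$ contains a nondegenerate continuum. So this curve has an irreducible component $D\subset\{\lambda_*\}\times\DD^n$ such that $E\cap D$ is uncountable and $x_i$ is not constant on $D$.

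Group the coordinates which are not constant on $D$ into $r$ \emph{blocks}, putting $l$ and $l'$ together when $x_l=x_{l'}$ on $D$. After multiplying $\gamma_k$ by a fixed element, we have $z_l=z_{l'}$ on $D$ within each block. Let $H\cong G^r$ and $\Gamma^r$ act diagonally on the blocks. Let $X'\cong X^r$ be the subvariety of $X^n$ defined by the equalities within blocks and by the values of the constant coordinates.

Let $\tilde{\mc N}\subset\DD^n$ be the set where the constant coordinates are close to their values on $D$, and the coordinates in each block are close to each other. Then $\mc N=\Gamma^r\backslash\tilde{\mc N}$ is a neighborhood of $X'$, and
\[\mc T=\{(\lambda,h\sigma_\lambda(z)):h\in H,\ z\in\tilde{\mc N}\}\]
is a principal $H$-bundle over $\CC\times\mc N$, of dimension $1+n+3r$. We compactify its fibers by means of $G\subset\PP^3$. The part above $\{\lambda_*\}\times X'$ becomes a projective compactification of $P^r$.

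\medskip\noindent\emph{Step 2: the remaining equations are very small.}
Let $(\lambda,z)\in E_k$ be close to $D$. In the fiber of $\mc T$ above $\lambda$, near $\sigma_\lambda(z)$, the equations $F^k_1=\cdots=F^k_n=0$ define a manifold $\{h\sigma_\lambda(z(h))\}$. It is parametrized by a ball of radius $s^c$ around $1$ in $H$. Let $\eta$ be the maximum of all the $\|F^k_\nu\|$ on the part of this manifold above the ball of half the radius.

\medskip\noindent{\bf Claim:} For every $\kappa$, only countably many points of $E\cap D$ are limits of points at which $\eta\geq s^\kappa$.

\begin{proof}[Proof of Claim]
Take $\delta$ much larger than $\kappa$, and consider a point with $\eta\geq s^\kappa$. On the nearby manifold defined by $\tilde F^k_1,\ldots,\tilde F^k_n$, some $\tilde F^k_\nu$ is at most $s^{-c}$ everywhere, at most $s^{\delta-c}$ at the center, and at least $s^\kappa/2$ somewhere in the half ball. By Harnack's inequality it has a zero on that manifold. So $\sigma_\lambda(z)$ is close to a component of dimension $3r$ of the set $\{\tilde F^k_1=\cdots=\tilde F^k_n=\tilde F^k_\nu=0\}\subset\mc T$.

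These equations are algebraic along the fibers of $\mc T$. By Fact \ref{tame}, the closures of their $3r$-dimensional components converge, in the compactified bundle, to an analytic set of dimension $3r$. By Chow's theorem, its part above $\{\lambda_*\}\times X'$ is algebraic. If the claim failed, this algebraic set would contain $\sigma_{\lambda_*}(D)$. But the Zariski closure of $\sigma_{\lambda_*}(D)$ has dimension at least $3r+1$, by Proposition \ref{AS}.
\end{proof}

The restrictions of the $F^k_\nu$ to the fibers of $\mc T$ are polynomials of bounded degree. Together they form a holomorphic section $\Phi^k$ of a fixed vector bundle on $\CC\times\mc N$, pulled back from $X^n$. We embed this bundle in a sum of line bundles, so that $\Phi^k$ has components. We define $\tilde\Phi^k$ in the same way.

If $\eta=0$, then $z(h)$ is constant by Lemma \ref{vertical}, and so $\Phi^k$ vanishes at $(\lambda,\pi(z))$. This argument works for any value $M$ in place of $M_k(\lambda)$, and any small $s>0$, subject to the displayed conditions on $V$, $B$ and $\|M\|$. Both $\eta$ and $\|\Phi^k\|$ are continuous and globally subanalytic in $(\lambda,z,M,1/s)$, so Fact \ref{tame}(3) applies to them. With the claim, this gives the following. \emph{For every $e$, uncountably many points of $E\cap D$ are limits of points of $E_k$ at which $\|\Phi^k\|\leq s^e$.}

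\medskip\noindent\emph{Step 3: monodromy.}
Take $e$ large and $\delta$ larger still. Each $F^k_\nu\circ\sigma$ is locally a combination of the components of $\Phi^k$, with coefficients independent of $k$. So at the points just found, some $n$ components of $\tilde\Phi^k$ have Jacobian at least $s^c$ in the variables $x$. One choice of components works for uncountably many limit points. Let $Y_k\subset\CC\times\mc N$ be the one-dimensional part of their zero set. It passes within $s^{e-c}$ of our points, above the same $\lambda$. The $Y_k$ converge to an analytic curve. This curve has a component $Y$ which contains the image of $D$. So $Y$ lies in $\{\lambda_*\}\times X'$, and is compact.

On $Y_k$ and on its lift to $\CC\times\tilde{\mc N}$, consider the function $\lambda-a_k$, the components of $\tilde\Phi^k$, and the Jacobian in $z$ of $\tilde F^k_1,\ldots,\tilde F^k_n$. On compact sets they have bounded valence, unless they are constant. Remove from $Y$ the limits of their isolated zeros. Remove also the singular points and the critical points of $x_i$ of the limit curve, and the limits of such points of the $Y_k$. Only countably many points are removed, so one of our limit points remains. Call it $x^0$.

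Follow a loop at $x^0$ in the rest of $Y$, and continue along it the branch of $Y_k$ near our point. This branch is a graph over a chain of $x_i$-discs of fixed size. By Fact \ref{tame}(4), the functions above vary by bounded factors or vanish identically. Therefore, all along the lifted path, the $F^k_\nu\circ\sigma$ are at most $s^{e-c}$ and the Jacobian is at least $s^c$. By the implicit function theorem, the lifted path is followed closely, above the same values of $\lambda$, by a path of nondegenerate zeros of $F^k_1\circ\sigma,\ldots,F^k_n\circ\sigma$. That path starts on $\gamma_k^{-1}C$, so it stays there.

Let $\Pi\subset\Gamma^r$ be the image of the fundamental group of the normalization of $Y$. The number of branches of $Y_k$ near $x^0$ is bounded. So there is $b\geq1$ such that the $b$-th power of every loop lifts to a closed loop of $Y_k$. For $\gamma\in\Pi$ we thus find points of $\gamma_k^{-1}C$ near $z,\gamma^bz,\gamma^{2b}z,\ldots$, which lie above one value of $\lambda$ and are joined above the disc $|\lambda-a_k|<\sqrt{\epsilon_k}$. By Proposition \ref{valence}, two of the first $N_0+1$ of them give the same point of $\overline\Sigma$. Hence $\gamma^{bN_0!}\in\Lambda_\infty$ for every $\gamma\in\Pi$.

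The $i$-th projection of $\Pi$ has finite index in $\Gamma$, so Remark \ref{twist} applies. Let $l$ be in the class $A$ of $i$. For generic $\lambda$, the image of $\Pi$ in the factors $i,l$ has all its $bN_0!$-th powers in the graph of conjugation by $h_l$. So its Zariski closure does not contain $G\times1$, and $x_l=x_i$ on $Y$ by Lemma \ref{pair}. Thus $l$ is in the block of $i$, and $h_l=1$. By Remark \ref{twist}, the class $A$ is diagonal and $\gamma_{k,l}=\gamma_{k,i}$. Then $\sep_A\to0$ at the points of our paths which converge to $D$. This contradicts the activity of $i$.
\end{proof}

\subsection{Analytic continuation}
We now combine Propositions \ref{valence} and \ref{fast}. We rescale at a nearly extremal path, in the spirit of the lemmas of Brody and Zalcman.

\begin{prop}\label{speed}
For every $R_0$ there is $r_0>0$ such that every path in $\Sigma$ above a disc $|\lambda-a|<r_0$, with $|a|\leq R_0$, has diameter at most $2\Delta$ in $\Lambda\backslash\DD^n$.
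\end{prop}
\begin{proof}
We work above $|\lambda|<R_0+2$, with $w$ as in Lemma \ref{weight}. For $|a|<R_0+1$ and $0<r\leq1$, put $\beta(a)=R_0+1-|a|$ and
\[U_{a,r}=\log\frac{r^2+|\lambda-a|^2}{r\,\beta(a)},\qquad m_N=\inf_{\ell,a,r}\ \max_\ell\Big(\frac wN+U_{a,r}\Big),\]
where $\ell$ runs over the essential paths. Since $U_{a,r}\geq\log|\lambda-a|-c$, Proposition \ref{fast} shows that $m_N>-\infty$ for each $N$.

Suppose that the proposition is false. After a small perturbation, we get essential paths above arbitrarily small discs on which $w$ is finite. So $m_N\to-\infty$. Choose $(\ell,a,r)$, depending on $N$, for which the maximum is less than $m_N+1$ and $\ell$ has diameter at most $\Delta$ modulo $\Lambda_1$. As $w\geq0$, we have $r/\beta(a)\to0$, and $|\lambda-a|<\sqrt r$ on $\ell$ for large $N$.

Choose $\gamma_N$ so that $\gamma_N0$ is at bounded distance from the start of $\ell$. Let $O_N$ be the component of $\overline\Sigma$ above $|\lambda-a|<\sqrt r$ which contains the image of $\ell$. Let $N_0$ be given by Proposition \ref{valence}. For large $R$, let $W$ be the component of $O_N(R)$ containing the image of $\ell$, and let $\tilde W\subset\Sigma$ be the component of its preimage containing $\ell$. The set $W$ is relatively compact. We will fix $R$ last, and all statements are meant for most $N$.

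Only finitely many elements of $\Gamma^n$ move $0$ by less than $2R$. Those among them which lie in $\gamma_N^{-1}\Lambda\gamma_N$ lie in $\Lambda_\infty$. So $\gamma_N^{-1}\tilde W$ is covered by the translates of the ball of radius $R$ under the group which they generate. In particular, $\Lambda_\infty$-invariant functions of $\gamma_N^{-1}z$ descend to $W$.

Let $\mc G$ be the Green function of $W$. For $r'>0$ let $\mc G_{r'}\geq0$ be the Green potential on $W$ for which $U_{a,r'}+\mc G_{r'}$ is harmonic. Its mass is at most $cN_0$.

\medskip\noindent{\bf Claim 1:} There is $c_1$, independent of $R$ and $N$, such that for each $r'$ some $y\in\ell$ satisfies $\mc G_r(y)+\mc G_{r'}(y)\leq c_1$.

\begin{proof}[Proof of Claim 1]
We use the coordinates $\gamma_N^{-1}z$, in which the start of $\ell$ converges to a point $\zeta$. Apply Lemma \ref{psh} at $\zeta$ to the index for which $\ell$ is essential. This gives $I$ and a function $\varphi$. Let $\chi$ be a cut-off function equal to $1$ near $\zeta_I$, supported in a small ball where $\varphi$ is strictly plurisubharmonic. For $v$ close to $\zeta_I$, add $c\varphi-c'$ to the sum of the $\Lambda_\infty$-translates of $\chi\log|z_I-v|$. For suitable constants this is a negative invariant plurisubharmonic function with a logarithmic pole at $v$. Comparing it with the Green function gives
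\[\mc G(y,y')\leq c+\log^+\frac1{d(x_l(y),x_l(y'))}\qquad(l\in I),\]
whenever $y$ is close to $\zeta$ in the coordinates $I$. Before $\ell$ leaves this neighborhood, some $x_l$ with $l\in I$ travels a definite distance. Choose a probability measure on this part of $\ell$ for which the distance of $x_l$ from its initial value is uniformly distributed. Its Green potential is bounded by a constant. By the symmetry of $\mc G$, the mean of $\mc G_r+\mc G_{r'}$ for this measure is at most $cN_0$.
\end{proof}

By Lemma \ref{psh} and the compactness of the closed ball of radius $R$, there is a function $\varphi_R\geq0$ on $W$, bounded independently of $N$, such that $w-\varphi_R$ is superharmonic on $\tilde W$. Thus
\[v_{r'}=\frac{w-\varphi_R}N+U_{a,r'}+\mc G_{r'}\]
is superharmonic. Let $\tilde W'\subset\tilde W$ be the part where $d(z,\Lambda\gamma_N0)<R-2\Delta$.

\medskip\noindent{\bf Claim 2:} For fixed $L\geq1$, we have $v_{Lr}\geq m_N-1$ on $\tilde W'$.

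\begin{proof}[Proof of Claim 2]
Otherwise take a component of $\{v_{Lr}<m_N-1\}$ which meets $\tilde W'$. On it $w$, and hence $d(0,z)$, is bounded. By the minimum principle it approaches the boundary of $\tilde W$. For large $N$ we have $w/N+U_{a,Lr}<m_N$ on it. So it cannot approach $|\lambda-a|=\sqrt r$, where $U_{a,Lr}$ is bounded below independently of $N$. It therefore contains a path of diameter greater than $\Delta$ modulo $\Lambda$, hence an essential path. This contradicts the definition of $m_N$.
\end{proof}

Put $\mu=(\lambda-a)/r$ and $L=3e^{c_1+2}$. Choose $y$ as in Claim 1, with $r'=Lr$. Claim 2 and the choice of $\ell$ give, at $y$,
\[\log\frac{L(1+|\mu|^2)}{L^2+|\mu|^2}=U_{a,r}-U_{a,Lr}\leq c_1+2.\]
Hence $|\mu(y)|<L$.

Run Brownian motion from $y$ until it leaves $\tilde W'$. By Claim 2, $v_r-m_N+1$ gives a nonnegative supermartingale, and its initial value is at most $c_1+2$. The image of the path under $\mu$ is a spherical Brownian motion, run for a time whose expectation is at most $c\,\mc G_r(y)$. Use the maximal inequality, Markov's inequality and the continuity of spherical Brownian paths. They give a constant $c_2$ and a modulus of continuity, \emph{both independent of $R$ and $N$}, such that with positive probability:
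\begin{itemize}
\item $w/N+U_{a,r}\leq m_N+c_2$ all along the path;
\item the total spherical time is at most $c_2$, and $|\mu|\leq c_2$ throughout;
\item $\mu$ has the given modulus of continuity in spherical time.
\end{itemize}

Such a path does not reach $|\lambda-a|=\sqrt r$. So it reaches distance $R-2\Delta$, and for large $R$ it contains at least $R/2\Delta$ successive essential paths. One of these takes spherical time at most $2c_2\Delta/R$. It lies above a disc $|\lambda-a'|\leq\epsilon r$, where $|a'-a|\leq c_2r$ and $\epsilon\to0$ as $R\to\infty$. Since $\beta(a')\geq\beta(a)/2$, on this path we have
\[\frac wN+U_{a',\epsilon r}\leq\frac wN+U_{a,r}+\log4\epsilon\leq m_N+c_2+\log4\epsilon.\]
For large $R$ this is less than $m_N$, a contradiction.
\end{proof}

\begin{cor}\label{recurrent}
Along almost every Brownian path on $\Sigma$, the function $\lambda$ comes arbitrarily close to every point of $\CC$ at arbitrarily late times.
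\end{cor}
\begin{proof}
If $\lambda$ converged, Proposition \ref{speed} would confine the path to a compact subset of the noncompact surface $\overline\Sigma$. This has probability zero. Now use Fact \ref{BM}.
\end{proof}

\subsection{Conclusion of the proof}\label{end}
Along a Brownian path on $\Sigma$, the bounded functions $z_i$ almost surely converge to limits $z_i^*\in\overline\DD$. Corollary \ref{recurrent} allows us to take these limits while $\lambda$ tends to any chosen small parameter $\lambda_1$.

\begin{proof}[Proof of Theorem \ref{line}]
(1) Suppose that the transcendence degree is less than $n$. Then the contact forms $\theta_i=dt_i-u_i\,dx_i$ are linearly dependent on $V$. Pass to a minimal set of indices for which they are dependent. There is now a relation $\sum a_i\theta_i=0$ with every $a_i\neq0$. It defines a linear form on $\fg^n$ which vanishes on $T_V$ and on no $\fg_i$. So we have a circuit.

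Let $\hat V$ be a smooth projective model over $\mc M$ of the field $\mc M(t,x)$, with morphisms to $(\PP^1)^n$ and $X^n$. Outside a discrete set of $\lambda$, the surface $\Sigma$ maps to $\hat V$. At each point of the image, the forms $\theta_i$ are dependent on the tangent space of $\hat V_\lambda$. Choose a small $\lambda_1$ outside this discrete set, and outside the exceptional set of Corollary \ref{manyq} for the curve $z(\Sigma)$.

For a set $I$ of indices, let $Y_I\subset X^I$ be the Zariski closure over $\CC$ of $x_I(\Sigma)$. Let $Z_I\subset(\PP^1)^n\times Y_I$ be the union of the singular locus and of the critical values of the map from $\hat V_{\lambda_1}$. By generic smoothness it is a proper subvariety. By the choice of $\lambda_1$, the map
\[(f_{\lambda_1}(z),x_I):\Sigma\longrightarrow(\PP^1)^n\times Y_I\]
has Zariski dense image. By Fact \ref{BM}, almost surely this map does not converge to a point of $Z_I$, for any $I$.

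Take such a path and let $I=\{i:|z_i^*|<1\}$. Choose later and later times at which $\lambda\to\lambda_1$ and the image in $\hat V$ converges. For $i\notin I$, the norm of $u_i$ is a constant times $(1-|z_i|^2)|f'_\lambda(z_i)|$. This tends to $0$, because the $f_\lambda$ are equicontinuous on $\overline\DD$. So at the limit point, the forms $dt_i$ for $i\notin I$ and $dt_i-u_i\,dx_i$ for $i\in I$ are dependent on $\hat V_{\lambda_1}$. They are independent at every smooth point of $(\PP^1)^n\times Y_I$. Hence the limit of $(f_{\lambda_1}(z),x_I)$ lies in $Z_I$, a contradiction.

(2) The transcendence degree is clearly at most $3n$. If it is smaller, then $T_V\neq\fg^n$. A minimal set of indices with this property is a circuit, because an index $i$ with $\fg_i\subset T_V$ could be removed.

Suppose that some $t_i$ in the circuit is algebraic over $\mc M$. For a generic small $\lambda_1$, the limit $f_{\lambda_1}(z_i^*)$ is then almost surely one of the finitely many values of $t_i$ at $\lambda_1$. This contradicts Fact \ref{BM}.

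So every $x_i$ is algebraic over $\mc M$, and $\lambda$ has finite valence on $\overline\Sigma$. If $\overline\Sigma$ had a Green function, the expected spherical time of $\lambda$ would be finite, contrary to Corollary \ref{recurrent}. Hence every bounded subharmonic function on $\overline\Sigma$ is constant. But Lemma \ref{psh}, with $\gamma_k=1$ and $\zeta$ a generic point of $z(\Sigma)$, gives a nonconstant one.
\end{proof}

\section{Generic Schwarzian equations and generic Fuchsian groups}\label{numbers}

We first put Sections \ref{fixedpts} and \ref{moving} together. Let $\mc K=\CC(q,\rho_q)$, a field of meromorphic functions on $Q$.

\begin{thm}\label{family}
Let $X$ be maximal. Let $z_1,\ldots,z_n$ be holomorphic maps from a connected open subset of $Q$ to $\DD$, such that $x_1,\ldots,x_n$ and the constant $\pi(0)$ are distinct. Put $p_i=\sigma_q(z_i)$ and $t_i=f_q(z_i)$.
\begin{enumerate}
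\item We have $\td_{\mc K}\mc K(t_1,x_1,\ldots,t_n,x_n)\geq n$.
\item If for each $i$ one of $t_i,x_i$ is algebraic over $\mc K$, then $\td_{\mc K}\mc K(p_1,\ldots,p_n)=3n$.
\end{enumerate}
\end{thm}
\begin{proof}
For the indices with $z_i$ constant, both statements follow from Proposition \ref{constant}, and the corresponding $p_i$ are meromorphic on all of $Q$. So it is enough to prove the statements for the other indices, over the field of all meromorphic functions on $Q$. A failure is witnessed by finitely many polynomial relations. Restrict to a generic line which joins a small parameter to a point of our open set. The relations remain nontrivial, and the $x_i$ remain nonconstant and distinct. This contradicts Theorem \ref{line}.
\end{proof}

We now return to the upper half-plane. Write $X=\Gamma\backslash\mathbb H$, where $0,1,\infty$ are fixed points of hyperbolic elements of $\Gamma$. The matrix entries of $\Gamma$ are then algebraic over its traces. Let $K\subset\CC$ be the smallest algebraically closed field which contains these entries and over which $X$ and its uniformizing Schwarzian equation are defined. Let $j_\Gamma$ be the automorphic function given by any nonconstant element of $K(X)$. The value $\infty$ is counted as algebraic.

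\begin{thm}\label{main}
Let $g\geq3$. For every $X$ outside a meagre set of measure zero in the moduli space of genus $g$, we have $\td_\QQ K=12g-12$. Moreover, the following hold for all $n$ and all $t_1,\ldots,t_n\in\mathbb H$ in distinct $\Gamma$-orbits.
\begin{enumerate}
\item We have $\td_KK\big(t_1,j_\Gamma(t_1),\ldots,t_n,j_\Gamma(t_n)\big)\geq n$.
\item Suppose that for each $i$ one of $t_i,j_\Gamma(t_i)$ lies in $K$, and that $t_i$ is neither a pole nor a critical point of $j_\Gamma$. Then
\[\td_KK\big(t_i,j_\Gamma(t_i),j'_\Gamma(t_i),j''_\Gamma(t_i):1\leq i\leq n\big)=3n.\]
\end{enumerate}
\end{thm}
\begin{proof}
Let $\mc B$ be the moduli space of curves of genus $g$ with a level $3$ structure and a projective structure. It is a smooth variety over $\QQ^{alg}$ of dimension $6g-6$. Let $\tilde{\mc B}$ be the space of marked projective structures. Holonomy is a local biholomorphism from $\tilde{\mc B}$ to the character variety \cite{Dumas}. So the Fuchsian structures form a totally real analytic submanifold of maximal dimension. Call a subset of $\tilde{\mc B}$ \emph{thin} if it is covered by countably many complex submanifolds of positive codimension. A thin set meets the Fuchsian locus in a meagre set of measure zero. We show that each assertion fails only on a thin set.

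By Proposition \ref{constant} with $m=0$, the pairs formed by a point $b\in\mc B$ and its holonomy character have a Zariski closure of dimension $12g-12$. Outside a thin set, such a pair is generic over $\QQ^{alg}$. This proves the first assertion.

Suppose that (1) fails, and let $\rho$ be the Fuchsian representation. Consider the point
\[\xi=\big(b,\rho,(t_i,\pi(t_i))_{i\leq n}\big).\]
The group $G$ acts on such tuples, on $\rho$ by conjugation and on the $t_i$ by homographies. Let $W$ be the Zariski closure of $G\xi$ over $\QQ^{alg}$. A generic point of $W$ is $h\xi$ with $h$ generic. By our normalization, $\rho$ and $h$ are algebraic over $h\rho h^{-1}$. So the generic fiber of the projection of $W$ to the coordinates $(b,\rho)$ has dimension less than $n$. Let $W^\circ$ be a dense $G$-invariant open subset, defined over $\QQ^{alg}$, on which all fibers have dimension less than $n$ and the $n$ points of the curve are distinct. It contains $\xi$, and there are only countably many such sets $W^\circ$.

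Consider the marked projective structures, together with $n$ points of the universal cover, whose holonomy and developing map give a point of $W^\circ$. They form a locally closed analytic set. If its image in $\tilde{\mc B}$ were not thin, it would have a holomorphic section above an open set. Restrict this section to the projective structures on one maximal surface, and choose the origin of $\DD$ generically. As $W^\circ$ is $G$-invariant, we may take $f_q$ as the developing map. We obtain maps $z_i(q)$ which contradict Theorem \ref{family}(1).

For (2), the four numbers attached to $t_i$ are interalgebraic over $K$ with the $2$-jet of $\pi^{-1}$ at $\pi(t_i)$. We repeat the argument with these jets in place of the pairs $(t_i,\pi(t_i))$. This time we choose $W^\circ$ so that its fibers have dimension less than $3n$, and so that on each fiber the relevant $t_i$ or $x_i$ takes finitely many values. Theorem \ref{family}(2) gives the contradiction.
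\end{proof}

The analogues of the classical theorems on the exponential function follow.

\begin{cor}
Let $X$ be as in Theorem \ref{main}, and let $t_1,\ldots,t_n\in\mathbb H$ lie in distinct $\Gamma$-orbits.
\begin{enumerate}
\item {\rm(Lindemann-Weierstrass with derivatives.)} If the $t_i$ lie in $K$, then the $3n$ numbers $j_\Gamma(t_i)$, $j'_\Gamma(t_i)$, $j''_\Gamma(t_i)$ are algebraically independent over $K$.
\item {\rm(Independence of logarithms.)} If the $j_\Gamma(t_i)$ lie in $K$, then the $t_i$ are algebraically independent over $K$.
\item {\rm(Gelfond-Schneider.)} If $h\in{\rm PSL}_2(K\cap\mathbb R)$ is not in $\Gamma$, then there is no $t\in\mathbb H$ for which $j_\Gamma(t)$ and $j_\Gamma(ht)$ both lie in $K$.
\end{enumerate}
\end{cor}
\begin{proof}
Statement (2) is a special case of Theorem \ref{main}(1). It shows that no point of $K$ is a pole or a critical point of $j_\Gamma$, so (1) follows from Theorem \ref{main}(2). In (3), the numbers $t$ and $ht$ would be dependent over $K$, so by (2) we would have $ht=\gamma t$ for some $\gamma\in\Gamma$. Then $t\in K$, which again contradicts (2).
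\end{proof}

\begin{rem}
The same proof applies with the curve held fixed. If $X$ is any maximal surface, for instance one defined over $\QQ^{alg}$, then (1) and (2) of Theorem \ref{main} hold for the multivalued solutions of almost every Schwarzian equation without singularities on $X$. We do not know whether (2) holds, as an inequality, without the hypothesis on $t_i$ and $j_\Gamma(t_i)$. It would be enough to prove that no circuit exists, and Proposition \ref{speed} holds for every circuit.
\end{rem}

\begin{thebibliography}{99}
\bibitem{Ax} J. Ax, \emph{On Schanuel's conjectures}, Ann. of Math. (2) 93 (1971), 252--268.
\bibitem{BKW} M. Bays, J. Kirby and A. J. Wilkie, \emph{A Schanuel property for exponentially transcendental powers}, Bull. Lond. Math. Soc. 42 (2010), 917--922.
\bibitem{Bishop} E. Bishop, \emph{Conditions for the analyticity of certain sets}, Michigan Math. J. 11 (1964).
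\bibitem{BCFN1} D. Bl\'azquez-Sanz, G. Casale, J. Freitag and J. Nagloo, \emph{Some functional transcendence results around the Schwarzian differential equation}, arXiv:1912.09963.
\bibitem{BCFN2} D. Bl\'azquez-Sanz, G. Casale, J. Freitag and J. Nagloo, \emph{A differential approach to Ax-Schanuel, I}, to appear in Ann. of Math., arXiv:2102.03384.
\bibitem{CFN} G. Casale, J. Freitag and J. Nagloo, \emph{Ax-Lindemann-Weierstrass with derivatives and the genus 0 Fuchsian groups}, Ann. of Math. (2) 192 (2020).
\bibitem{vdDM} L. van den Dries and C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996).
\bibitem{Dumas} D. Dumas, \emph{Complex projective structures}, Handbook of Teichm\"uller theory, Vol. II, Eur. Math. Soc., 2009.
\bibitem{DK} D. Dumas and R. P. Kent IV, \emph{Bers slices are Zariski dense}, J. Topol. 2 (2009), arXiv:0807.4509.
\bibitem{Ete} S. Eterovi\'c, \emph{A Schanuel property for $j$}, Math. Log. Q. 64 (2018).
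\bibitem{Fed} M. V. Fedoryuk, \emph{Asymptotic analysis: linear ordinary differential equations}, Springer, 1993.
\bibitem{Green} L. Greenberg, \emph{Maximal Fuchsian groups}, Bull. Amer. Math. Soc. 69 (1963).
\bibitem{Hayman} W. K. Hayman, \emph{Multivalent functions}, 2nd ed., Cambridge University Press, 1994.
\bibitem{Magid} A. Magid, \emph{Lectures on differential Galois theory}, Amer. Math. Soc., 1994.
\bibitem{Marg} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.
\bibitem{PT} J. Pila and J. Tsimerman, \emph{Ax-Schanuel for the $j$-function}, Duke Math. J. 165 (2016), 2587--2605.
\bibitem{RY} D. Revuz and M. Yor, \emph{Continuous martingales and Brownian motion}, 3rd ed., Springer, 1999.
\bibitem{Sch} T. Schneider, \emph{Arithmetische Untersuchungen elliptischer Integrale}, Math. Ann. 113 (1937).
\bibitem{YC} Y. Yomdin and G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.
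\end{thebibliography}

\end{document}
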